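# Multiplicities of Hecke eigenforms on GL(n): the non-cuspidal case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the multiplicity of every system of Hecke eigenvalues in the space of all automorphic forms on $\mathrm{GL}_n$ over a number field. It is the minimal number of generators of an explicit ideal, which depends only on the orders of Rankin–Selberg $L$-functions. Multiplicity one holds exactly when a certain quiver has no oriented cycle, and it fails for $\mathrm{GL}_n(\mathbb Z)$ for every $n\ge3$. Every zero of order $r$ of a completed Rankin–Selberg $L$-function gives rise to a system of eigenvalues of multiplicity exactly $2^r$.

---

On the modular surface, an automorphic function which is an eigenfunction of all the Hecke operators is determined up to a scalar by its eigenvalues. For cusp forms, this can be read off the Fourier expansion. The other eigenfunctions are the constants and the suitably normalized Eisenstein series.

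For $\mathrm{GL}_n$ over a number field, the corresponding question is settled in the discrete spectrum. The cuspidal case is due to Shalika [Sk], Piatetski-Shapiro [PS] and Jacquet–Shalika [JS], and the residual case to Mœglin–Waldspurger [MW1]. Outside the discrete spectrum, we know from [L] and [JS] which systems of eigenvalues occur. They correspond bijectively to the *cuspidal data* $D=\{\sigma_1,\dots,\sigma_k\}$, that is, to the multisets of cuspidal representations, not necessarily unitary, of groups $\mathrm{GL}_{n_i}$ with $\sum n_i=n$.

It is harder to say how often each system occurs. Franke [F] described the graded pieces of a filtration on the space of automorphic forms, but the number of eigenforms depends on the extensions between these pieces. In this article we determine that number, for all $n$, all number fields and arbitrary ramification.

Let $T$ be a finite set of places containing the infinite places and those where $D$ ramifies. Consider the automorphic forms which are unramified outside $T$ and have there the Hecke eigenvalues of $D$. They form a representation of $\prod_{v\in T}\mathrm{GL}_n(F_v)$. Let $m(D)$ be the Jordan–Hölder multiplicity, in this representation, of the $T$-component of $\sigma_1\boxplus\dots\boxplus\sigma_k$. If $D$ is spherical at every place, $m(D)$ is simply the dimension of the space of spherical eigenforms with these eigenvalues.

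Write $\nu=|\det|$, and let $\Lambda$ denote the completed Rankin–Selberg $L$-function. Put
$$e(\sigma,\tau)=\begin{cases}-1&\text{if }\tau=\sigma,\\ 0&\text{if }\tau=\sigma\nu,\\ 1&\text{if }\tau=\sigma\nu^{-1},\\ \operatorname{ord}_{s=1}\Lambda(s,\sigma\times\tau^\vee)&\text{otherwise.}\end{cases}$$
Let $W\subset\mathfrak S_k$ be the stabilizer of $(\sigma_1,\dots,\sigma_k)$. Put $R=\mathbb C[[x_1,\dots,x_k]]$ and $S=R^W$, and let $\mathfrak m$ be the maximal ideal of $S$. With $\operatorname{Sym}=\sum_{\gamma\in W}\gamma$, we define an ideal of $S$ by
$$I(D)=\sum_{w\in\mathfrak S_k}\operatorname{Sym}(R\,\kappa_w),\qquad \kappa_w=\prod_{\alpha<\beta}(x_{w(\alpha)}-x_{w(\beta)})^{e(\sigma_{w(\alpha)},\sigma_{w(\beta)})}.$$

**Theorem 1.** *For every cuspidal datum $D$, we have $m(D)=\dim I(D)/\mathfrak mI(D)$.*

The *quiver* of $D$ has as vertices the distinct members of $D$, with an arrow from $\sigma$ to $\tau$ when $e(\sigma,\tau)>0$.

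**Theorem 2.** *We have $m(D)=1$ if and only if the quiver of $D$ has no oriented cycle.*

The multiplicities also detect the exact order of each zero.

**Theorem 3.** *Let $\sigma$ and $\tau$ be unitary cuspidal representations, let $0<\operatorname{Re}\rho<1$, and let $r$ be the order of vanishing of $\Lambda(s,\sigma\times\tau^\vee)$ at $\rho$. Let $a\ge1$, and let $D$ consist of $a$ copies of $\sigma\nu^{1/2}$, $a$ copies of $\sigma\nu^{-1/2}$ and one copy of $\tau\nu^{1/2-\rho}$. Then*
$$m(D)=2^{\min(a,r)}.$$

For example, a nontrivial zero of the Riemann zeta function gives a system of eigenvalues for $\mathrm{GL}_5(\mathbb Z)$ whose eigenspace has dimension $2$ if the zero is simple, and $4$ otherwise. Likewise, the analytic rank of an elliptic curve over $\mathbb Q$ is the base $2$ logarithm of a multiplicity.

The closest earlier work is that of Kapranov, Schiffmann and Vasserot [KSV]. They describe the spherical pseudo-Eisenstein series over $\mathbb Q$ by a shuffle algebra, and find that the zeros of the zeta function produce cubic relations in it. The function field analogue of this description is in [SV]. The failure of multiplicity one for $\mathrm{GL}_3(\mathbb Z)$ is essentially dual to their observation, and the idea of computing with constant terms as shuffle products is theirs. The role of oriented cycles goes back to the wheel conditions of Feigin–Odesskii [FO] (see also [N]), and the kernels $\kappa_w$ are those of Kontsevich–Soibelman [KoS]. To our knowledge, the multiplicity formula for arbitrary cuspidal data and Theorem 3 are new.

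Our main tool is Franke's theorem that Eisenstein series generate all automorphic forms, which he proved by truncating according to the size of the exponents. We use it to identify a generalized eigenspace with the continuous dual of $I(D)$.

Parts 1 and 2 recall what we need about $L$-functions and Eisenstein series. Part 3 is commutative algebra and can be read on its own: we count the generators of $I(D)$. Part 4 proves Theorem 1. Part 5 deduces Theorems 2 and 3 and gives examples.

## 1. Cuspidal data and their $L$-functions

### 1.1. Cuspidal data

Let $F$ be a number field, $\mathbb A$ its ring of adeles, $G=\mathrm{GL}_n$, and $K=\prod K_v$ the standard maximal compact subgroup. Automorphic forms are $K$-finite, finite under the centre of the enveloping algebra, and of moderate growth. We do not fix a central character.

A cuspidal representation $\sigma$ is the twist of a unitary one by $\nu^{\operatorname{ex}\sigma}$, for a unique real number $\operatorname{ex}\sigma$. We use the same notation for essentially square-integrable local representations.

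Fix $D$ and $T$ as in the introduction, and number the $\sigma_i$ so that equal members are consecutive. Let $\mathcal H^T$ be the spherical Hecke algebra outside $T$, and $\mathcal H_T$ the full Hecke algebra at the places of $T$. The algebra $\mathcal H^T$ acts on the $K^T$-fixed vectors of $\Pi=\sigma_1\boxplus\dots\boxplus\sigma_k$ by a character $\chi_D$. By [JS, II, Theorem 4.4], $\chi_D$ determines $D$.

**Definition 1.1.1.** In the space of $K^T$-invariant automorphic forms, $\mathcal E(D)$ is the eigenspace of $\mathcal H^T$ for $\chi_D$, and $\mathcal A(D)$ is the generalized eigenspace. The number $m(D)$ is the multiplicity of $\Pi_T$ as a Jordan–Hölder factor of the $\mathcal H_T$-module $\mathcal E(D)$.

This makes sense because $\mathcal E(D)$ is a union of modules of finite length. Note that $m(D)$ counts subquotients, and is not the number of embeddings of $\Pi$.

### 1.2. Rankin–Selberg $L$-functions

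We use the following results from [JS], [Sh] and the appendix of [MW1]. Here $\sigma$ and $\tau$ are cuspidal.

- **(L1)** The function $\Lambda(s,\sigma\times\tau^\vee)$ is meromorphic. Its poles are simple, and lie exactly at the points $s$ where $\tau=\sigma\nu^s$ or $\tau=\sigma\nu^{s-1}$.
- **(L2)** We have $\Lambda(s,\sigma\times\tau^\vee)=\epsilon(s)\Lambda(1-s,\tau\times\sigma^\vee)$, where $\epsilon$ is entire and has no zeros.
- **(L3)** In the half-plane $\operatorname{Re}s+\operatorname{ex}\sigma-\operatorname{ex}\tau\ge1$, the completed and the partial $L$-functions have no zeros, and they have the same poles.

**Lemma 1.2.1.** *If $\sigma\ne\tau$, then $e(\sigma,\tau)\ge0$. If $e(\sigma,\tau)>0$, then either $\tau=\sigma\nu^{-1}$ or $0<\operatorname{ex}\tau-\operatorname{ex}\sigma<1$. In particular, $e(\sigma,\tau)$ and $e(\tau,\sigma)$ are not both positive.*

*Proof.* The first assertion is (L1). By (L2) and (L3), a zero at $s=1$ forces $0<1+\operatorname{ex}\sigma-\operatorname{ex}\tau<1$. ∎

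## 2. Eisenstein series and Franke's theorem

### 2.1. Eisenstein series

Choose a $K_T$-type that occurs in $\Pi_T$. Let $\theta\in\mathcal H_T$ be the corresponding idempotent, and put $B=\theta\mathcal H_T\theta$. The multiplicity of $\Pi_T$ in a module $U$ of finite length equals that of the simple $B$-module $\theta\Pi_T$ in $\theta U$.

For $w\in\mathfrak S_k$, consider the normalized induced representation
$$\sigma_{w(1)}\nu^{x_{w(1)}}\times\dots\times\sigma_{w(k)}\nu^{x_{w(k)}},$$
realized in functions on $G(\mathbb A)$. Let $P_w$ be the standard parabolic subgroup from which it is induced. Take the vectors fixed by $K^T$ and $\theta$, and expand the flat sections in Taylor series at $x=0$. They generate a free $R$-module $V_w$ of finite rank, consisting of functions $G(\mathbb A)\to R$. The algebra $B$ acts $R$-linearly on $V_w$. An element $h\in\mathcal H^T$ acts by a scalar $\hat h\in S$, independent of $w$, with $\hat h(0)=\chi_D(h)$.

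For a finitely generated module $J$ over $R$ or $S$, let $J^\vee$ be the space of continuous linear forms $J\to\mathbb C$. By the Artin–Rees lemma, submodules are closed, and a continuous linear form on a submodule extends continuously.

The Eisenstein series $E(f)$ and the standard intertwining operators $M_{w'w}$ are meromorphic. Near $x=0$, their poles are cleared by a nonzero polynomial $q$. We extend them $R$-linearly to $f\in V_w$. Then $qE(f)$ has values in $R$, and $\lambda\circ(qE(f))$ is an automorphic form for each $\lambda\in R^\vee$. These constructions commute with the Hecke operators. We use two further facts.

- **(E1)** We have $E(M_{w'w}f)=E(f)$ and $M_{w''w'}M_{w'w}=M_{w''w}$. The cuspidal part of the constant term of $E(f)$ along a standard parabolic subgroup $P$ is $\sum_{P_{w'}=P}M_{w'w}f$ ([MW2, II.1.7 and IV.1]).
- **(E2)** An automorphic form is zero if the cuspidal parts of its constant terms along all standard parabolic subgroups, including $G$, are zero ([MW2, I.3.4]).

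**Theorem 2.1.1** (Franke [F, §6]; see also [FS, §1]). *The space of automorphic forms is spanned by the Taylor coefficients of the Eisenstein series built from cusp forms on Levi subgroups, each series being first multiplied by a polynomial that clears its poles near the point of expansion.*

The coefficients coming from a datum $D'\neq D$ lie in another generalized eigenspace. Hence $\theta\mathcal A(D)$ is spanned by the forms $\lambda\circ(qE(f))$, with $f\in V_w$ and $\lambda\in R^\vee$.

### 2.2. Normalized intertwining operators

Put
$$Z_w=\prod_{\alpha<\beta}\Lambda\big(1+x_{w(\alpha)}-x_{w(\beta)},\ \sigma_{w(\alpha)}\times\sigma_{w(\beta)}^\vee\big),\qquad N_{w'w}=\frac{Z_w}{Z_{w'}}M_{w'w}.$$
By Langlands' formula and (L2), $N_{w'w}$ is the product of a unit of $R$ and the local normalized intertwining operators at the places of $T$ ([MW1, I.1–I.2]).

Each $\sigma_{i,v}$ is generic, so it is a product of essentially square-integrable representations $\delta$. The local normalized operators are composites of *elementary operators*, each of which exchanges two adjacent factors $\delta\times\delta'$. We recall their properties from [MW1, I] and the Langlands classification.

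- **(N1)** The elementary operators for $\delta\times\delta'$ and $\delta'\times\delta$ are inverse to each other. If $\operatorname{ex}\delta\ge\operatorname{ex}\delta'$, the first is holomorphic at $x=0$.
- **(N2)** The representation $\Pi_v$ occurs exactly once in the product of all the $\delta$, in any order. If the exponents are weakly decreasing, the operator that reverses the order has image $\Pi_v$ at $x=0$.

We also need a global sign, due to Keys and Shahidi [KeS, Proposition 6.3].

- **(N3)** For $\sigma$ cuspidal, the standard intertwining operator on $\sigma\nu^{x_1}\times\sigma\nu^{x_2}$ is holomorphic at $x=0$, where it equals $-1$.

## 3. The ideal of a quiver

### 3.1. Statements

In this part, the $\sigma_i$ are just letters. The function $e$ is any integer-valued function on pairs of letters such that $e(\sigma,\sigma)=-1$ and, for $\sigma\ne\tau$, we have $e(\sigma,\tau)\ge0$ and $e(\sigma,\tau)e(\tau,\sigma)=0$. We keep the definitions of the introduction and write $I=I(D)$.

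Let $\Delta$ be the product of the $x_i-x_j$ with $i<j$ and $\sigma_i=\sigma_j$. The $W$-antisymmetric series are exactly the elements of $\Delta S$. Therefore
$$\operatorname{Sym}(R\Delta^{-1})=S.\tag{1}$$
As $\Delta\kappa_w\in R$, the set $\operatorname{Sym}(R\kappa_w)$ is an ideal of $S$. Since $\gamma\kappa_w=\kappa_{\gamma w}$ for $\gamma\in W$, this ideal depends only on the word $\mathbf w=\sigma_{w(1)}\cdots\sigma_{w(k)}$. We denote it by $I(\mathbf w)$.

**Proposition 3.1.1.** *The ideal $I$ is nonzero. It is principal if and only if the quiver has no oriented cycle.*

**Proposition 3.1.2.** *Suppose that $D$ consists of $a$ letters $y$, $a$ letters $z$ and one letter $t$. Suppose that $e(z,t)=e(t,y)=r\ge1$ and $e(y,z)=1$. Then there is an isomorphism of vector spaces*
$$I/\mathfrak mI\simeq\textstyle\bigwedge^\bullet\big(\mathbb C[X]/X^{\min(a,r)}\big).$$

These are proved in 3.2 and 3.3.

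### 3.2. Proof of Proposition 3.1.1

Order the distinct letters, and let $\mathbf w$ be the word that lists them in this order, with equal letters together. Then $\kappa_w=c_w/\Delta$ with $c_w\in S$. By (1), $I(\mathbf w)=c_wS\ne0$. If there is no oriented cycle, we can choose the order so that no arrow goes from an earlier letter to a later one. Then $c_w=\pm1$, and $I=S$.

Suppose now that there is an oriented cycle through the distinct letters $\sigma_{i_1},\dots,\sigma_{i_l}$. The differences of the variables $x_{i_1},\dots,x_{i_l}$ generate a prime ideal $\mathfrak p$ of $R$, and $\Delta\notin\mathfrak p$. In any ordering of these indices, some arrow of the cycle goes from an earlier index to a later one. So $\Delta\kappa_w\in\mathfrak p$ for all $w$. Hence $I\subset\mathfrak p$, and $I\ne S$.

On the other hand, no two letters are joined by arrows in both directions. So the elements $c_w$ attached to an order and to its reverse are coprime. Both lie in $I$, which is therefore not principal. ∎

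### 3.3. Proof of Proposition 3.1.2

**Lemma 3.3.1.** *Let $\mathbf u$ and the $\mathbf u_j$ be words with the same multiset of letters. If $I(\mathbf u)\subset\sum_jI(\mathbf u_j)$, then $I(\mathbf{buc})\subset\sum_jI(\mathbf b\mathbf u_j\mathbf c)$ for all words $\mathbf b$ and $\mathbf c$.*

*Proof.* Let $W'\subset W$ be the subgroup that moves only the variables of $\mathbf u$. We have $\kappa_{\mathbf{buc}}=\kappa_{\mathbf u}\kappa'$, where $\kappa'$ is $W'$-invariant and does not depend on the order of the letters of $\mathbf u$. As a module over $R^{W'}$, the ring $R$ is generated by polynomials in the variables of $\mathbf u$. Summing first over $W'$, we obtain $I(\mathbf{buc})=\operatorname{Sym}(R^{W'}I(\mathbf u)\kappa')$. ∎

We now call the variables $y_1,\dots,y_a,z_1,\dots,z_a,t$.

**Lemma 3.3.2.** *We have $I=\sum_{i=0}^aI(z^iy^atz^{a-i})$.*

*Proof.* We have four relations.

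1. $I(z^iy^j)$ is the unit ideal, by (1).
2. $I(zyz^{i-1})$ is the unit ideal for $i\ge1$. Indeed, (1) applied to $z_2,\dots,z_i$ shows that it contains $\sum_l\prod_{l'\ne l}(y-z_{l'})/(z_l-z_{l'})$. This sum is $1$, by Lagrange interpolation.
3. $I(tzy)\subset I(ytz)+I(zyt)$. These three ideals are generated by $(t-y)^r$, $y-z$ and $(z-t)^r$ respectively.
4. $I(yt)$ is the unit ideal.

By Lemma 3.3.1, we may use these relations inside any word. By the first, we may assume that the part following $t$ is $z^iy^j$. Suppose $j>0$. If $i=0$, the fourth relation moves one $y$ to the left of $t$. If $i>0$, the second and third relations do so. By induction, we reduce to words with no $y$ after $t$. Finally, we apply the first relation to the part preceding $t$. ∎

Take $z_l-t$ and $y_l-t$ as new variables, again called $z_l$ and $y_l$. Let $R'\subset R$ be the ring of series symmetric in the $y_l$. Put
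$$Y(X)=\prod_l(X-y_l),\qquad\mathfrak a_l=(z_l^r,\,Y(z_l))\subset R'.$$
Write $\Delta(y)$ and $\Delta(z)$ for the Vandermonde products. The kernel of the word $z^iy^atz^{a-i}$ is
$$\pm\frac{\prod_{l\le i}z_l^r\ \prod_{l>i}Y(z_l)}{\Delta(y)\Delta(z)}.$$
Sum first over the permutations of the $y_l$, using (1). Lemma 3.3.2 then gives
$$\Delta(z)\,I=(\mathfrak a_1\cdots\mathfrak a_a)^{\mathrm{sgn}},\tag{2}$$
where the superscript denotes the part that is antisymmetric in the $z_l$.

**Lemma 3.3.3.** *Multiplication $\mathfrak a_1\otimes_{R'}\dots\otimes_{R'}\mathfrak a_a\to\mathfrak a_1\cdots\mathfrak a_a$ is an isomorphism.*

*Proof.* The two generators of $\mathfrak a_l$ are coprime. So $\mathfrak a_l$ has the free resolution
$$C_l:\ R'\to R'^{\,2},\qquad 1\mapsto(Y(z_l),-z_l^r).$$
The element $z_l$ is not a zero divisor on $\mathfrak a_1\otimes\dots\otimes\mathfrak a_{l-1}$, because this module comes by base change from the ring without the variable $z_l$. By induction, $C_1\otimes\dots\otimes C_a$ is a free resolution of $J=\bigotimes\mathfrak a_l$.

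Let $\mathfrak p$ be a nonzero prime ideal, and let $c$ be the number of $l$ with $\mathfrak a_l\subset\mathfrak p$. The other $\mathfrak a_l$ are free at $\mathfrak p$, so $J_{\mathfrak p}$ has projective dimension at most $c$. If $c>0$, then $\mathfrak p$ contains $Y(0)$ and $c$ of the $z_l$, and these form a regular sequence. So in all cases $R'_{\mathfrak p}$ has depth at least $c+1$. By the Auslander–Buchsbaum formula, $\mathfrak p$ is not associated to $J$.

Thus $J$ is torsion-free. The multiplication map is surjective and generically bijective, so it is an isomorphism. ∎

*End of the proof of the proposition.* The algebra $H=R'/\mathfrak mR'$ is the quotient of $\mathbb C[z_1,\dots,z_a]$ by the symmetric polynomials without constant term. In it, $Y(z_l)=z_l^a=0$. The resolution $C_l$ therefore gives $\mathfrak a_l/\mathfrak m\mathfrak a_l=H\oplus H/z_l^r$. Taking antisymmetric parts is exact, so (2) and Lemma 3.3.3 give
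$$I/\mathfrak mI\simeq\Big(\bigoplus_{L\subset\{1,\dots,a\}}H/(z_l^r:l\in L)\Big)^{\mathrm{sgn}}\simeq\bigoplus_{j=0}^a\big(H/(z_1^r,\dots,z_j^r)\big)^{\mathrm{sgn}_j}.$$
Here $\mathrm{sgn}_j$ is the sign character of $\mathfrak S_j\times\mathfrak S_{a-j}$.

The invariants of this group in $H$ have as a basis the Schur polynomials in $z_1,\dots,z_j$ indexed by partitions in a $j\times(a-j)$ rectangle. Hence $H^{\mathrm{sgn}_j}$ has as a basis the elements
$$d_{\mathbf b}=\det(z_\alpha^{b_\beta})_{\alpha,\beta\le j}\cdot\Delta(z_{j+1},\dots,z_a),\qquad 0\le b_1<\dots<b_j<a.$$
The $\mathfrak S_{a-j}$-invariants of $H$ are generated by $z_1,\dots,z_j$. So, antisymmetrizing first over $\mathfrak S_{a-j}$, we see that the $\mathrm{sgn}_j$-part of the ideal $(z_1^r,\dots,z_j^r)$ is spanned by the $d_{\mathbf b}$ with $b_j\ge r$. The $j$-th summand is therefore $\bigwedge^j(\mathbb C[X]/X^{\min(a,r)})$. ∎

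## 4. Hecke eigenforms

### 4.1. Isolating the isobaric constituent

For each $v\in T$, choose any order on the factors $\delta$ of the $\sigma_{i,v}$, and twist the factors of $\sigma_{i,v}$ by $\nu^{x_i}$. Inducing, taking the tensor product over $T$ and applying $\theta$, we obtain a free $R$-module with an action of $B$. There are finitely many such modules, and each $V_w$ is isomorphic to one of them. Let $U$ be their direct sum.

Let $B_c$ be the image of $B$ in $\operatorname{End}(U/(x_1,\dots,x_k)^cU)$. Choose an idempotent of the finite-dimensional algebra $B_1$ which has rank one on $\theta\Pi_T$ and kills the other simple modules. The surjections $B_{c+1}\to B_c$ have nilpotent kernels, so it lifts to an idempotent $\varepsilon\in\varprojlim B_c$.

This idempotent acts on the $V_w$ and, by Theorem 2.1.1, on $\theta\mathcal A(D)$. It commutes with $\mathcal H^T$, with intertwining operators and with the formation of Eisenstein series. By construction,
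$$m(D)=\dim\varepsilon\theta\mathcal E(D).\tag{3}$$

**Lemma 4.1.1.** *Each $\varepsilon V_w$ is free of rank one over $R$, and $N_{w'w}$ induces an isomorphism $\varepsilon V_w\to\varepsilon V_{w'}$.*

*Proof.* On each summand of $U$, the image of $\varepsilon$ is a direct factor, hence free. It has rank one by (N2).

Consider an elementary operator exchanging $\delta\times\delta'$, with $\operatorname{ex}\delta\ge\operatorname{ex}\delta'$. Choose an order with weakly decreasing exponents in which $\delta$ precedes $\delta'$. The given operator is then one step in a reduced factorization of the operator that reverses this order. All the steps are holomorphic by (N1), and by (N2) none of them kills $\Pi_v$ at $x=0$. By Nakayama's lemma, the given operator is an isomorphism on the images of $\varepsilon$.

The other elementary operators are the inverses of these. The lemma follows. ∎

The group $W$ acts on $R$-valued functions through their values. An element $\gamma\in W$ sends $\varepsilon V_w$ to $\varepsilon V_{\gamma w}$, and we have $\gamma Z_w=Z_{\gamma w}$ and $\gamma N_{w'w}=N_{\gamma w',\gamma w}\gamma$.

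**Lemma 4.1.2.** *There are generators $f_w$ of the $\varepsilon V_w$ such that $N_{w'w}f_w=f_{w'}$, and $\gamma f_w=f_{\gamma w}$ for all $\gamma\in W$.*

*Proof.* The formula $\gamma*f=N_{1,\gamma}(\gamma f)$ defines a semilinear action of $W$ on $\varepsilon V_1$. The group $W$ is generated by transpositions of adjacent equal members $\sigma$. For such a transposition, the standard operator equals $-1$ at $x=0$, by (N3). So does the ratio $\Lambda(1+u,\sigma\times\sigma^\vee)/\Lambda(1-u,\sigma\times\sigma^\vee)$ at $u=0$, by (L1).

Hence the action is trivial modulo the maximal ideal of $R$. The average of any generator is therefore an invariant generator $f_1$. We put $f_w=N_{w,1}f_1$. ∎

### 4.2. The generalized eigenspace

Let $\Theta\in S$ be the product of the $x_i-x_j$ over the pairs with $\sigma_j=\sigma_i\nu$. By (L1), (L3) and the definition of $e$,
$$\Theta Z_w\in R^\times\kappa_w.\tag{4}$$
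By (E1) and Lemma 4.1.2, the function
$$E^*=\Theta Z_wE(f_w)$$
does not depend on $w$. A priori, its values lie in the fraction field of $R$.

**Proposition 4.2.1.** *The values of $E^*$ lie in $I=I(D)$ and span a dense subspace of it. The map $\lambda\mapsto\lambda\circ E^*$ is an isomorphism $I^\vee\to\varepsilon\theta\mathcal A(D)$.*

*Proof.* By (E1), the cuspidal part of the constant term of $E^*$ along $P$ is $\sum_{P_w=P}\Theta Z_wf_w$. Group the terms according to their words. By Lemma 4.1.2, the word $\mathbf w$ contributes the function
$$C_{\mathbf w}(g)=\operatorname{Sym}\big(\Theta Z_wf_w(g)\big).$$
By (4), its values lie in $I(\mathbf w)$.

We claim that they span a dense subspace of $I(\mathbf w)$. Since $f_w$ is nonzero modulo the maximal ideal, there is a $g$ such that $f_w(g)$ is a unit. Left translation of $g$ by the positive real points of the centre of the Levi subgroup multiplies $f_w(g)$ by a nonzero constant times $\exp(\sum u_ix_i)$, where $u\in\mathbb R^k$ is arbitrary. These exponentials span a dense subspace of $R$. The claim follows from (4).

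Now choose a nonzero polynomial $q\in S$ that clears all denominators, and let $\lambda\in R^\vee$. The functions $\lambda\circ(qC_{\mathbf w})$ for distinct words lie in distinct generalized isotypic spaces of cusp forms on Levi subgroups. By (E2), the automorphic form $\lambda\circ(qE^*)$ is therefore zero if and only if all these functions are zero. By the claim, this happens if and only if $\lambda(qI)=0$.

Since $qI$ is closed in $R$, it is the closed span of the values of $qE^*$. This proves the first assertion. Every continuous linear form on $qI$ extends to $R$, so $\lambda\mapsto\lambda\circ E^*$ does map $I^\vee$ to $\varepsilon\theta\mathcal A(D)$. It is injective by density.

Finally, by Theorem 2.1.1 and Lemma 4.1.1, the target is spanned by forms $\lambda\circ(bE^*)$. Here $\lambda\in R^\vee$, and $b$ is an element of the fraction field such that $bE^*$ has values in $R$. By the first assertion, $bI\subset R$. So $\phi\mapsto\lambda(b\phi)$ is an element of $I^\vee$, and it maps to the given form. ∎

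### 4.3. The eigenspace

**Lemma 4.3.1.** *The elements $\hat h-\hat h(0)$, for $h\in\mathcal H^T$, generate the ideal $\mathfrak m$.*

*Proof.* Let $a_\sigma$ be the number of times $\sigma$ occurs in $D$, and put $p_{\sigma,j}=\sum_{\sigma_i=\sigma}x_i^j$. The $p_{\sigma,j}$ with $1\le j\le a_\sigma$ form a basis of $\mathfrak m/\mathfrak m^2$, and those with $j>a_\sigma$ lie in $\mathfrak m^2$.

For $v\notin T$, let $A_{\sigma,v}$ be the Satake matrix of $\sigma_v$, and $q_v$ the cardinality of the residue field. For each $b\ge1$, the Satake isomorphism provides an $h$ with
$$\hat h=\sum_i\operatorname{tr}(A_{\sigma_i,v}^b)\,q_v^{-bx_i}=\sum_\sigma\operatorname{tr}(A_{\sigma,v}^b)\sum_{j\ge0}\frac{(-b\log q_v)^j}{j!}\,p_{\sigma,j}.$$
Let $\ell$ be a linear form on $\mathfrak m/\mathfrak m^2$ that kills all the $\hat h-\hat h(0)$. By Nakayama's lemma, it suffices to show that $\ell=0$. Put $Q_\sigma(X)=\sum_{j\ge1}\ell(p_{\sigma,j})X^j/j!$. Then, for all $v\notin T$ and $b\ge1$,
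$$\sum_\sigma\operatorname{tr}(A_{\sigma,v}^b)\,Q_\sigma(-b\log q_v)=0.$$

Suppose that $\ell\ne0$. Among the $\tau$ with $Q_\tau\ne0$, choose one for which $\operatorname{ex}\tau$ is least. Multiply the last identity by $\operatorname{tr}(A_{\tau,v}^{-b})q_v^{-bs}\log q_v$, and sum over $v$ and $b$. We obtain
$$\sum_\sigma Q_\sigma\Big(\frac d{ds}\Big)\frac{(L^T)'}{L^T}(s,\sigma\times\tau^\vee)=0,$$
first for large $\operatorname{Re}s$ and then everywhere. By (L1) and (L3), the terms with $\sigma\ne\tau$ are holomorphic at $s=1$, while the term with $\sigma=\tau$ has a pole there. This is a contradiction. ∎

*Proof of Theorem 1.* An element $h\in\mathcal H^T$ sends $\lambda\circ E^*$ to $\lambda\circ(\hat hE^*)$. So, under the isomorphism of Proposition 4.2.1, $\varepsilon\theta\mathcal E(D)$ corresponds to the linear forms that kill $(\hat h-\hat h(0))I$ for every $h$. By Lemma 4.3.1, these are the linear forms on $I/\mathfrak mI$. We conclude by (3). ∎

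**Remarks 4.3.2.**

1. The theorem shows that $m(D)$ is finite and does not depend on $T$.
2. Suppose that $D$ is spherical at every place, including the infinite ones. Then $\Pi_T$ is the only constituent of $\mathcal A(D)$ with a nonzero $K_T$-fixed vector, and this vector is unique up to a scalar. So $m(D)=\dim\mathcal E(D)^K$, as stated in the introduction. By the first remark, the forms in this space are eigenforms at all finite places.

## 5. Multiplicities and zeros

### 5.1. Proofs of Theorems 2 and 3

By Lemma 1.2.1, the results of Part 3 apply to cuspidal data. Theorem 2 then follows from Theorem 1 and Proposition 3.1.1.

For Theorem 3, put $y=\sigma\nu^{1/2}$, $z=\sigma\nu^{-1/2}$ and $t=\tau\nu^{1/2-\rho}$. We have $\operatorname{ex}z<\operatorname{ex}t<\operatorname{ex}y$ and $e(y,z)=1$. Moreover,
$$e(z,t)=\operatorname{ord}_{s=\rho}\Lambda(s,\sigma\times\tau^\vee)=r,\qquad e(t,y)=\operatorname{ord}_{s=1-\rho}\Lambda(s,\tau\times\sigma^\vee)=r,$$
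where the last equality is (L2). If $r=0$, the quiver has no cycle, and $m(D)=1$. If $r\ge1$, we apply Theorem 1 and Proposition 3.1.2. ∎

**Remark 5.1.1.** By Lemma 1.2.1, an oriented cycle has at least three vertices, and it contains an arrow $\sigma\to\sigma\nu^{-1}$. So $m(D)=1$ whenever $k\le2$, and whenever no two members of $D$ differ by a twist by $\nu$. This is why the phenomenon is invisible on $\mathrm{GL}_2$.

### 5.2. Examples over $\mathbb Q$

**Corollary 5.2.1.** *Consider the Hecke eigenspaces in the automorphic forms on $\mathrm{GL}_n(\mathbb Z)\backslash\mathrm{GL}_n(\mathbb R)/\mathrm O(n)$.*

1. *For $n=3$, every nonzero eigenspace has dimension $1$, except those of the data $\{\nu^{u+1/2},\nu^{u-1/2},\nu^{u+1/2-\rho}\}$, where $u\in\mathbb C$ and $\rho$ is a nontrivial zero of $\zeta$. These have dimension $2$.*
2. *For $n=5$ and $\rho$ as above, the eigenspace of $\{\nu^{1/2},\nu^{1/2},\nu^{-1/2},\nu^{-1/2},\nu^{1/2-\rho}\}$ has dimension $2$ if $\rho$ is simple, and $4$ otherwise.*
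3. *For every $n$, there is an eigenspace of dimension $2^{\lfloor n/3\rfloor}$.*

*Proof.* For $n=3$, a datum with a cycle consists of three everywhere unramified characters, that is, of powers of $\nu$. By Lemma 1.2.1, exactly one arrow of the cycle lowers the exponent. So the datum has the stated form. The dimensions in the first two assertions are given by Theorem 3, since twisting by $\nu^u$ does not change $e$.

For the third assertion, take $\lfloor n/3\rfloor$ triples as in the first, with values of $u$ whose real parts are far apart. Add at most two further characters, with exponents far from all the others. There are no arrows between these groups. So $I(D)$ is a product of $\lfloor n/3\rfloor$ ideals in disjoint sets of variables, each with two minimal generators. ∎

**Corollary 5.2.2.** *Let $C$ be an elliptic curve over $\mathbb Q$ of analytic rank $r$, and let $\pi$ be the associated unitary cuspidal representation ([BCDT]). Let $D$ be the datum for $\mathrm{GL}_{2a+2}$ made of $\pi$ and of $a$ copies of each of the characters $\nu^{1/2}$ and $\nu^{-1/2}$. Then $m(D)=2^r$ for every $a\ge\max(r,1)$.*

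*Proof.* Apply Theorem 3 with $\sigma=1$, $\tau=\pi$ and $\rho=1/2$. ∎
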